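\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bF}{\mathbb{F}}
\newcommand{\bX}{\mathbb{X}}\newcommand{\bA}{\mathbb{A}}\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}\newcommand{\bC}{\mathbf{C}}\newcommand{\bk}{\mathbf{k}}
\newcommand{\bw}{\mathbf{w}}\newcommand{\mO}{\mathcal{O}}\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}\newcommand{\mL}{\mathcal{L}}\newcommand{\mP}{\mathcal{P}}
\newcommand{\mA}{\mathcal{A}}\newcommand{\mH}{\mathcal{H}}\newcommand{\mT}{\mathcal{T}}
\newcommand{\mN}{\mathcal{N}}\newcommand{\fg}{\mathfrak{g}}\newcommand{\fm}{\mathfrak{m}}
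\newcommand{\fp}{\mathfrak{p}}\newcommand{\fu}{\mathfrak{u}}\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SSup}{\mathrm{SS}}\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\rank}{rk}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ord}{ord}

\title{Finite length in the mod~$p$ cohomology of unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the representations of $\GL_n(L)$ given by non-Eisenstein Hecke eigenspaces of mod~$p$ automorphic forms on definite unitary groups have finite length. The integer~$n$, the prime~$p$ and the $p$-adic field~$L$ are arbitrary, and there is no genericity or multiplicity one hypothesis. We also prove that an admissible unitary Banach representation of $\GL_n(L)$ with an infinitesimal character has reduction of finite length. Both results follow from a local theorem. We attach to an admissible mod~$p$ representation a singular support, which is a set of Higgs fields on the Fargues--Fontaine curve, and we show that the representation has finite length if these Higgs fields are nilpotent.
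\end{abstract}

\section{Introduction.}

Let $p$ be a prime number, let $L$ be a finite extension of $\bQ_p$, and let $k_E$ be a finite field of characteristic~$p$. The mod~$p$ Langlands program seeks to attach to a Galois representation $\bar\rho: G_L \to \GL_n(k_E)$ an admissible smooth representation of $\GL_n(L)$ over~$k_E$. Beyond $\GL_2(\bQ_p)$, the main candidates are global. One realizes $\bar\rho$ as the restriction of an automorphic Galois representation~$\bar r$, and one takes the corresponding Hecke eigenspace $\pi(\bar r)$ in a space of mod~$p$ automorphic forms of infinite level at a place above~$p$. These representations are admissible by construction. They are expected to have finite length (see \cite{BHHMS2} for precise conjectures), but admissibility implies neither this nor finite generation.

\paragraph{} When $n = 2$, $L$ is unramified and $\bar\rho$ is generic, Dotto and Le~\cite{DL} showed that the diagram of $\pi(\bar r)$, in the sense of~\cite{BP}, is determined by~$\bar\rho$. A diagram is a finite amount of data, and to pass from it to the whole representation one needs finiteness theorems. For $\GL_2$ these are now available.

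\begin{thm}[\cite{BHHMS2,HW,BHHMS3,Bertoletti,Sorgdrager,Zhao,DLLM}]\label{thm:known}
If $p > 2$, the representations of $\GL_2(L)$ given by non-Eisenstein Hecke eigenspaces in the mod~$p$ cohomology of Shimura curves and of definite quaternion algebras have finite length.
\end{thm}

The first four of these references treat unramified~$L$ and generic~$\bar\rho$, by an explicit analysis of diagrams and characteristic cycles. The general case is due to Dotto, Le, Le~Hung and Morra~\cite{DLLM}, building on the work of Sorgdrager and Zhao on Gelfand--Kirillov dimension.

These proofs bound the number of constituents of maximal dimension by a multiplicity. For $\GL_2$ the remaining constituents are characters, which are easy to control. For $n \geq 3$ there are representations of many intermediate dimensions, and they are not classified. One must then rule out that a large representation is an increasing union of small ones. No bound on dimensions can do this, because it really happens for the unit group of a quaternion algebra. We know of no published finite length theorem for Hecke eigenspaces with $n \geq 3$. Our first main result treats all~$n$ (see Theorem~\ref{thm:global} for the setting).

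\begin{thm}\label{thm:introglobal}
Let $\pi(\bar r)$ be a Hecke eigenspace of mod~$p$ automorphic forms on a definite unitary group in $n$ variables, with $\bar r$ absolutely irreducible. Then $\pi(\bar r)$ has finite length as a representation of $\GL_n(L)$.
\end{thm}

\noindent There is no assumption on $p$, on $L$, on $\bar\rho$, or on the tame level. Our second main result is local. It is a mod~$p$ counterpart of Harish-Chandra's theorem that an admissible representation of a real reductive group with an infinitesimal character has finite length.

\begin{thm}\label{thm:banach}
Let $\Pi$ be an admissible unitary Banach representation of $\GL_n(L)$ whose locally $\bQ_p$-analytic vectors have an infinitesimal character. Then the reduction mod~$p$ of the unit ball of~$\Pi$ has finite length.
\end{thm}

\noindent In particular $\Pi$ is topologically of finite length. This question is raised in \cite[\S 1.2]{DPS}; for $n = 2$ see also~\cite{Ding}.

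\paragraph{} Both theorems come from the following construction. Let $C$ be a complete algebraically closed nonarchimedean field of characteristic~$p$. A character $\theta: M_n(L) \to 1 + \fm_C$ defines an approximate character of every small congruence subgroup of $\GL_n(L)$. We define the \emph{singular support} of an admissible representation as, roughly, the set of $\theta$ that occur in it to arbitrarily high precision. By $p$-adic Hodge theory, $\theta$ is the same thing as a Higgs field $\mO^n \to \mO^n \otimes \mL$ on the Fargues--Fontaine curve, for a line bundle $\mL$ of degree $[L:\bQ_p]$. We show in Theorem~\ref{thm:casimir} that infinitesimal characters force the singular support to consist of nilpotent Higgs fields. The heart of the paper is then the following result.

\begin{thm}\label{thm:main}
An admissible smooth representation of $\GL_n(L)$ over $k_E$ with nilpotent singular support has finite length.
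\end{thm}

\begin{rk}
Several ingredients have models elsewhere. Central elements of the enveloping algebra are used to bound characteristic varieties in \cite{AW} and \cite{Sorgdrager}, and we take the infinitesimal characters of completed cohomology from~\cite{DPS}. Bernstein inequalities for Iwasawa algebras are proved in \cite{AW} in characteristic zero, and in \cite{Timmins,Zhao} for groups of rank one in characteristic~$p$. Nilpotent singular support is a notion from the geometric Langlands program, and the tangent space computation in \S\ref{sec:tangent} follows Laumon's study of the global nilpotent cone~\cite{Laumon}. Higgs bundles on the Fargues--Fontaine curve are also considered in~\cite{Fong}. The contradiction at the end of our proof is an analogue of Loeb's theorem on invariant plurisubharmonic functions~\cite{Loeb}.
\end{rk}

\paragraph{} Let us describe the proof of Theorem~\ref{thm:main}. Write $G = \GL_n(L)$, and let $M$ be the dual of the representation. If the length is infinite, one reduces to the case where $M$ is pure and contains a decreasing sequence of nonzero $G$-stable submodules $M_j$ with zero intersection. The rate at which $M_j$ tends to zero near a Higgs field~$\theta$ defines a function $u(\theta)$. This function is $G$-invariant, it is finite at some nilpotent point, and it tends to infinity at the origin.

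The analytic half of the argument (\S\ref{sec:minimum}) shows that $u$ satisfies a minimum principle on discs of Hecke modifications. It rests on comparing an upper bound for the dimension of the nilpotent cone (\S\ref{sec:prelim}) with a lower bound for the dimension of~$M$ (\S\ref{sec:bernstein}), by means of the localizations constructed in \S\ref{sec:support}. The geometric half (\S\ref{sec:moves}) starts from any nilpotent Higgs field, passes finitely many times from the centre of such a disc to its boundary, and reaches a Higgs field with a conjugate arbitrarily close to the origin. This contradicts the properties of~$u$. All the modified bundles have to remain trivial, and it is here that we use that the group is split. The argument gives no bound for the length. Theorems~\ref{thm:banach} and~\ref{thm:introglobal} are deduced in \S\ref{sec:casimir} and~\S\ref{sec:global}.

\subsection{Notation and conventions.}

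Put $f = [L:\bQ_p]$. Let $\varpi$ be a uniformizer of~$L$ and $q$ the order of its residue field. The coefficient field $E/\bQ_p$ is finite, with ring of integers $\mO_E$ and residue field~$k_E$. Put $G = \GL_n(L)$ and $K = \GL_n(\mO_L)$. We regard $\fg = M_n(L)$ as a Lie algebra of dimension $N = fn^2$ over~$\bQ_p$, and we fix a $\bZ_p$-basis $Y_1, \ldots, Y_N$ of $M_n(\mO_L)$.

For $l \geq 2$ let $K_l = 1 + p^lM_n(\mO_L)$. Let $\Lambda_l = \bF_p[\![K_l]\!]$, with maximal ideal~$\fm_l$, and put $b_i = \exp(p^lY_i) - 1$. Elements of $\Lambda_l$ are power series in the ordered monomials~$b^\alpha$, and $\fm_l^a$ consists of the series with no term of degree less than~$a$. We have $[b_i, b_j] \in \fm_l^{p^l}$, and $\exp$ is a homomorphism from $p^lM_n(\mO_L)$ to $K_l/K_{2l-1}$. Replacing $l$ by $l+1$ replaces $b_i$ by~$b_i^p$.

Since $k_E$ is finite, we may regard smooth representations as representations over~$\bF_p$. A \emph{$G$-module} is the Pontrjagin dual $M$ of an admissible smooth representation of~$G$. It is finitely generated over each~$\Lambda_l$. Its \emph{dimension} is the degree $d$ of the Hilbert--Samuel polynomial $\dim M/\fm_l^aM$. Equivalently, $M$ has grade $N - d$, and this does not depend on the open uniform subgroup used~\cite{Venjakob}. We call $M$ \emph{pure} if all its nonzero $\Lambda_l$-submodules have dimension~$d$. For $m \in M$ we put $\ord(m) = \sup\{a : m \in \fm_2^aM\}$.

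Let $\bk = \bF_p(\!(t)\!)$, with $v(t) = 1$. The letter $C$ denotes a complete algebraically closed extension of~$\bk$ with real valuation~$v$. Analytic spaces are Berkovich spaces, affinoids are strict, and smooth affinoids may have a boundary. For a reduced affinoid $S$ over $\bk$, we write $s \mapsto \bar s$ for the reduction map to $\overline S = \mathrm{Spec}\,\mO(S)^\circ/t$. We write $\mH(s)$ for the completed residue field of~$s$. Limits of sequences that need not converge are taken along a fixed nonprincipal ultrafilter.

\section{Preliminaries on the Fargues--Fontaine curve.}\label{sec:prelim}

\subsection{Vector bundles.}

Let $X = X_C$ be the Fargues--Fontaine curve of $L$ and~$C$. We use the following results from \cite{FF}, \cite{KL} and \cite[Chapter~II]{FS}.

\begin{enumerate}
\item[(V1)] Every vector bundle on $X$ is a direct sum of stable bundles $\mO(\lambda)$, with $\lambda \in \bQ$. We have $H^0(\mO) = L$, and $H^0(\mO(\lambda)) = 0$ for $\lambda < 0$. If $\lambda \geq 0$, then $\mO(\lambda)$ is globally generated and $H^1(\mO(\lambda)) = 0$. Spaces of sections are Banach spaces over~$L$.
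\item[(V2)] The functor $H^0(\mO(1/h))$ is represented by the perfected open unit disc with a Lubin--Tate group law, on which $\varpi$ acts by $z \mapsto z^{q^h}$.
\item[(V3)] In a family of rank $r$ bundles parametrized by a perfectoid space or a diamond, the locus of geometrically trivial fibres is open. Over this locus the trivializations form a pro-\'etale $\GL_r(L)$-torsor \cite[II.2.19, II.2.20]{FS}. On a perfectoid base, such a torsor reduces to $\GL_r(\mO_L)$ on a Berkovich neighbourhood of any given point \cite[Proposition~8.4.6]{KL}.
\end{enumerate}

By (V1), an extension of trivial bundles is trivial, and a bundle containing $\mO^r$ with colength one is isomorphic to $\mO(1/h) \oplus \mO^{r-h}$ for some~$h$. Also by (V1), \emph{every subsheaf of colength one of $\mO(1/h)$ is trivial}; this is the surjectivity of the Gross--Hopkins period map. The \emph{hull} of a subbundle $\mA \subset \mO^r$ is the smallest subbundle $W \otimes \mO$, with $W \subset L^r$, that contains it. The quotient of the hull by $\mA$ has strictly positive slopes.

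Sections of $\mO(e)$ are elements $s$ of the period ring $B$ with $\varphi(s) = \varpi^es$. We give them the Gauss norm for which $\varpi$ and $[t]$ have the same norm.

\begin{lemma}\label{lem:limits}
Let $C$ be the ultraproduct of a sequence of valued fields~$C_j$. Every bounded sequence $s_j \in H^0(X_{C_j}, \mO(e))$ has a limit in $H^0(X_C, \mO(e))$. The formation of limits commutes with sums, products and norms.
\end{lemma}
\begin{proof}
The equation $\varphi(s_j) = \varpi^es_j$ bounds the $s_j$ uniformly on every annulus. On a given annulus they are therefore uniformly approximated by sums $\sum_{|i| \leq I}[x_{i,j}]\varpi^i$ with bounded~$x_{i,j}$. For such sums the limit is defined termwise. The compatibilities follow from the continuity of the Witt polynomials.
\end{proof}

\subsection{Higgs fields.}

Let $\bX$ be the open unit polydisc of dimension $N$ over~$\bk$. We identify $\bX(C)$ with the group of continuous characters $\theta: \fg \to 1 + \fm_C$, by the coordinates $\theta_i = \theta(Y_i) - 1$. The group law is written additively, so that $(p\theta)_i = \theta_i^p$. The group $G$ acts by conjugation on the perfection of~$\bX$, hence on its underlying topological space, which is metrizable. Put $v(\theta) = \min_iv(\theta_i)$. For a tuple $\bw$ of positive numbers, let $D_\bw$ be the subgroup defined by $v(\theta_i) \geq w_i$. We write $D_w$ if all the $w_i$ are equal to~$w$.

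The map $x \mapsto \log[x]$ identifies $1 + \fm_C$ with the sections of $\mO(1)$ on the curve for~$\bQ_p$. Let $\mL$ be the pullback of this line bundle to~$X$. It has degree~$f$. The trace form gives a $G$-equivariant identification
\[
\bX(C) = H^0(X, \gl \otimes \mL), \qquad \text{where } \gl = \mathcal{E}nd(\mO^n),
\]
and similarly over any perfectoid base. So a point of $\bX$ is a Higgs field $\theta: \mO^n \to \mO^n \otimes \mL$. It is \emph{nilpotent} if $\theta^n = 0$.

Let $\theta$ be nilpotent, and put $\mE_m = \ker\theta^m \subset \mO^n$. The \emph{type} of $\theta$ is the list of the ranks and degrees of $\mE_1, \ldots, \mE_n$. There are finitely many types, because $\mO^n/\mE_m$ embeds in $\mO^n \otimes \mL^m$. We put
\[
\kappa(\theta) = \Big(-\sum_m\rank\mE_m,\ -\sum_m\deg\mE_m\Big)
\]
and order these pairs lexicographically. Let $\fp \subset \gl$ be the stabilizer of the flag~$\mE_\bullet$, and let $\fu$ be its nilradical. At the generic point of~$X$, the Jordan normal form shows that the commutant of $\theta$ lies in $\fp$ and that $[\fp, \theta] = \fu \otimes \mL$. Hence $\mathrm{ad}\,\theta$ has generic rank $2\rank\fu$. We put
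\[
\delta(\theta) = f\rank\fu.
\]

\subsection{The dimension of the nilpotent cone.}\label{sec:tangent}

The next proposition is a uniform version of the statement that the Higgs fields of a given type form a space of dimension at most~$\delta$.

\begin{pp}\label{pp:tangent}
Let $\theta^* \in \bX$ be nilpotent. There exist a neighbourhood $\mathcal U$ of $K\theta^*$, a tuple $\bw \in \bZ[1/p]_{>0}^N$ and an integer $k_0$ with the following property. Let $k \geq k_0$ and let $\theta, \theta' \in \bX(C)$ be nilpotent. Assume that $\theta$ lies in $\mathcal U$ and has the type of~$\theta^*$, that $\kappa(\theta') \leq \kappa(\theta^*)$, and that $\xi = \theta' - \theta$ lies in $D_{p^k\bw}$. Then $v(\xi_i) = p^kw_i$ for at most $\delta(\theta^*)$ indices~$i$.
\end{pp}
\begin{proof}
Write $\delta = \delta(\theta^*)$. Let $\Gamma$ be the $\bQ$-span of the value group of $\mH(\theta^*)$. It is countable, and it is the same for all points of~$K\theta^*$. Choose positive real numbers $w_1^*, \ldots, w_N^*$ that are $\bQ$-linearly independent modulo~$\Gamma$, and choose tuples $\bw_j \in \bZ[1/p]_{>0}^N$ tending to~$\bw^*$.

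If the proposition is false, we obtain counterexamples $\theta_j, \theta_j'$ for~$\bw_j$, with $k_j \to \infty$ and with $\theta_j$ approaching~$K\theta^*$. Let $\theta$ and $\xi$ be the limits of $\theta_j$ and of $p^{-k_j}(\theta_j' - \theta_j)$. Then $\theta$ lies over $K\theta^*$, and
\begin{equation}\label{eqn:toomany}
v(\xi_i) = w_i^* \text{ for more than $\delta$ indices } i.
\end{equation}

Using the flag of~$\theta$, define
\[
\mT = \{(A, \eta) \in \gl/\fp \oplus (\gl \otimes \mL) : \eta \equiv [A, \theta] \bmod \fu \otimes \mL\}.
\]
This is an extension of $\gl/\fp$ by $\fu \otimes \mL$. Since $\fu$ is dual to $\gl/\fp$, its degree is~$\delta$. The map $\gl \to \mT$ given by $A \mapsto (A, [A, \theta])$ is generically surjective. So $\mT$ contains a trivial bundle with colength~$\delta$.

We claim that $\xi$ comes from a section of~$\mT$. A kernel of rank $r$ and degree $-e$ is given by a nowhere vanishing section $P$ of $(\bigwedge^r\mO^n)(e)$, its Pl\"ucker vector, which is unique up to~$L^\times$. The condition that a section $P$ lies in $\bigwedge^r\ker\theta^m$ is a linear equation $\ell(\theta)P = 0$, where $\ell$ is polynomial in~$\theta$.

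We may assume that the type of $\theta_j'$ is independent of~$j$. The limit of $\theta'_j$ is~$\theta$, so the kernels for $\theta_j'$ have rank at most that of the kernels for~$\theta$. The ranks are equal because $\kappa(\theta_j') \leq \kappa(\theta)$. A nonzero limit of normalized Pl\"ucker vectors for $\theta_j'$ is a multiple of the Pl\"ucker vector for~$\theta$. So the degrees for $\theta_j'$ are at most those for~$\theta$, and again they are equal. Thus $\theta_j$, $\theta_j'$ and $\theta$ have the same type.

Fix~$m$. Choose Pl\"ucker vectors $P_j$ for $\ker\theta_j^m$ with a nonzero limit~$P$. Choose Pl\"ucker vectors $P_j'$ for $\ker\theta_j'^m$ so that $\|P_j' - P_j\|$ is minimal. This distance has limit zero. We show that $p^{-k_j}(P_j' - P_j)$ is bounded along the ultrafilter. If not, there are integers $k_j' \to \infty$, with $k_j - k_j' \to \infty$, such that $p^{-k_j'}(P_j' - P_j)$ has a nonzero limit~$\dot P$. Subtracting the equations $\ell(\theta_j)P_j = 0$ and $\ell(\theta_j')P_j' = 0$ gives $\ell(\theta)\dot P = 0$. Since $P$ vanishes nowhere, $\dot P = \mu P$ with $\mu \in L$. But then $P_j'/(1 + p^{k_j'}\mu)$ is closer to $P_j$ than $P_j'$ is, a contradiction.

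So the difference quotients of all the Pl\"ucker vectors have limits. These limits and $\xi$ satisfy the linearizations of the equations of the variety of pairs formed by a flag and an element of its nilradical. The limits therefore define a section $A$ of $\gl/\fp$ with $(A, \xi) \in H^0(\mT)$. The section $A$ is regular because the Pl\"ucker vectors of $\theta$ vanish nowhere. This proves the claim.

The bundle $\mT$ is defined over the completed algebraic closure $C_0$ of $\mH(\theta)$, whose value group is~$\Gamma$. Choose a chain $\mT_0 \subset \cdots \subset \mT_\delta = \mT$ over~$C_0$, with $\mT_0$ trivial and with quotients of length one. A section of $\mT_i$ has an image in $\mT_i/\mT_{i-1}$, which is an element of an untilt. Adjoining this element and tilting back, we obtain an algebraically closed extension whose value group has rational rank at most one over the previous one. Since $H^1(\mT_{i-1}) = 0$, we can subtract a section defined over this extension and obtain a section of~$\mT_{i-1}$. The sections of $\mT_0$ do not depend on the field. Hence $\xi$ is defined over a field whose value group has rational rank at most $\delta$ over~$\Gamma$. This contradicts~\eqref{eqn:toomany}.
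\end{proof}

\section{Singular support.}\label{sec:support}

\subsection{Families of polydiscs.}

For large $l$ the group $K_l$ is nearly commutative. We use this to localize $G$-modules over~$\bX$.

\begin{defn}
A \emph{family} is a triple $\mF = (S, \gamma, w)$, where $S$ is a smooth equidimensional affinoid over~$\bk$, $\gamma$ is an $N$-tuple of topologically nilpotent elements of the perfection of $\mO(S)$, and $w \in \bZ[1/p]_{>0}$. We regard $\gamma$ as a map $S \to \bX$, and we write $|\mF|$ for the compact set $\gamma(S) + D_w \subset \bX$.

An integer $l \geq 2$ is \emph{large} for $\mF$ if the elements $g_i = \gamma_i^{p^l}$ lie in $\mO(S)$ and there is $w_0 \leq w$ such that $v(\gamma) \geq w_0$ on~$S$, the numbers $p^lw_0$ and $p^lw$ are integers, and $p^lw_0 > 2w$.
\end{defn}

Fix a large~$l$. Let $A_0$ be the completion of $\mO(S) \otimes \Lambda_l$ that has the ordered monomials in the $t^{-p^lw_0}b_i$ as an orthonormal basis over $\mO(S)$. It is a Banach algebra with unit ball~$A_0^\circ$, and $\gr A_0 = \gr\mO(S) \otimes \gr\Lambda_l$. Put
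\[
x_i = t^{-p^lw}(b_i - g_i).
\]
Let $A^\circ$ be the $t$-adic completion of the subring $A_0^\circ[x_1, \ldots, x_N]$ of~$A_0$, and let $A = A_{\mF,l} = A^\circ[1/t]$.

\begin{lemma}\label{lem:algebra}
The ring $A^\circ$ is Noetherian, and $A^\circ/t$ is the commutative polynomial ring in the $x_i$ over $\mO(S)^\circ/t$. The ring $A$ is flat over $\Lambda_l$ on both sides, and $A_{\mF,l} = A_{\mF,l+1} \otimes_{\Lambda_{l+1}} \Lambda_l$.
\end{lemma}
\begin{proof}
The ring $A_0$ is flat over $\Lambda_l$ because the same is true of the graded rings \cite[Proposition~1.2]{ST}. For the next step we use an argument of Berthelot \cite[\S 3.5]{Berthelot}. The commutators $[b_i, b_j]$ have valuation at least $p^{2l}w_0 > 2p^lw$. Hence $[x_i, x_j]$ and $[x_i, A_0^\circ]$ lie in~$tA_0^\circ$. If we filter $A_0^\circ[x]$ by the degree in~$x$, the graded ring is thus generated over $A_0^\circ$ by $N$ central elements. So $A_0^\circ[x]$ is Noetherian, and its $t$-adic completion is Noetherian and flat over it. Inverting $t$ shows that $A$ is flat over~$A_0$.

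The ordered monomials identify $A_0$, as a module, with the corresponding commutative affinoid algebra. By induction on the degree in~$x$, this identifies $A_0^\circ[x]$ with its commutative analogue. So the ordered monomials $x^\alpha$ are an orthonormal basis of~$A$, and $A^\circ/t$ is as claimed. Finally, passing from $l$ to $l+1$ replaces $x_i$ by~$x_i^p$. Thus $A_{\mF,l}$ is free over $A_{\mF,l+1}$ on the monomials $x^\alpha$ with all $\alpha_i < p$, or equivalently on the corresponding monomials~$b^\alpha$.
\end{proof}

For a $G$-module~$M$, it follows that $M_\mF = A \otimes_{\Lambda_l} M$ is independent of $l$ and exact in~$M$. A \emph{lattice} in $M_\mF$ is a finitely generated $A^\circ$-submodule that spans it. A lattice defines a complete $t$-adic valuation $v_\mF$ on~$M_\mF$, which we also regard as a function on~$M$. Changing $l$ or the lattice changes $v_\mF$ by a bounded amount. We write $O(1)$ for a quantity that is bounded independently of the vector under consideration.

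\begin{lemma}\label{lem:compare}
Let $M$ be a $G$-module.
\begin{enumerate}
\item If $S$ is a finite union of affinoid subdomains~$S_j$, then $v_\mF = \min_jv_{\mF|S_j} + O(1)$ on~$M_\mF$.
\item If $|\mF| \subset |\mF_1| \cup \cdots \cup |\mF_r|$, then $v_\mF \geq \min_jv_{\mF_j} + O(1)$ on~$M$.
\item If $g \in G$ and $gD_w \subset D_{w'}$, then $v_{(S,\gamma,w)}(m) \geq v_{(S,g\gamma,w')}(gm) + O(1)$ for $m \in M$.
\item If $S$ is a $\bk$-point, $\gamma = 0$ and $w \in \bZ$, then $v_\mF = p^2w\ord + O(1)$ on~$M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Tate's acyclicity theorem, the augmented \v{C}ech complex of the algebras $A$ is exact. It is bounded and its terms are flat over~$\Lambda_l$, so it remains exact after tensoring with~$M$. Now apply the open mapping theorem.

(2) Suppose first that $\mF'$ is a family with a morphism $S' \to S$ such that $\gamma' + D_{w'} \subset \gamma + D_w$ over~$S'$. There is then a homomorphism $A \to A'$, and so $v_{\mF'} \geq v_\mF + O(1)$. Equality holds if the homomorphism is faithfully flat modulo $t$ for some choice of formal models of $S$ and~$S'$. Indeed, the base change of a lattice is then a lattice, and the map on reductions is injective.

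This applies to the family over $S \times \mathrm{Sp}\,\bk\langle T_1, \ldots, T_N\rangle$ with centre $(\gamma_i + t^wT_i)_i$ and any $w' > w$, since $x_i$ maps to $T_i^{p^l}$ modulo~$t$. We may therefore assume that $w \geq w_j$ for all~$j$. Let $S_j' \subset S \times S_j$ be the affinoid subdomain where $\gamma \in \gamma_j + D_{w_j}$. The map $\coprod S_j' \to S$ is flat and surjective. By Raynaud's flattening theorem \cite[Theorem~5.2]{BL}, it has faithfully flat formal models after passing to finite affinoid covers. Using~(1), we find that $v_\mF = \min_jv_{(S_j',\gamma,w)} + O(1)$. The projections $S_j' \to S_j$ now give the result.

(3) Choose $j$ with $g^{-1}K_{l+j}g \subset K_l$ for all~$l$. Modulo terms of valuation at least $p^{2l-1}w_0$, the ordered expansion of $g^{-1}\exp(p^{l+j}Y_i)g$ in $A_{(S,\gamma,w),l}$ is that of the function $\theta \mapsto (g\theta)(p^{l+j}Y_i)$ on $\gamma + D_w$. For $l$ large we have $p^{2l-1}w_0 \geq p^{l+j}w'$. Conjugation by $g^{-1}$ then takes the generators $x_i$ of $A_{(S,g\gamma,w'),l+j}$ into $A^\circ_{(S,\gamma,w),l}$, and so extends to a continuous homomorphism.

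(4) We may take $l = 2$ and $A = A_0$. Then $\gr M_\mF = \gr\bk \otimes \gr M$.
\end{proof}

\begin{defn}
The \emph{singular support} $\SSup(M)$ is the set of $\theta \in \bX$ such that $M_\mF \neq 0$ whenever $|\mF|$ is a neighbourhood of~$\theta$. We say that $M$, or the representation dual to~$M$, has \emph{nilpotent singular support} if every point of $\SSup(M)$ is nilpotent.
\end{defn}

By exactness, the singular support of a subquotient of $M$ is contained in $\SSup(M)$. The set $\SSup(M)$ is also $G$-stable. Indeed, let $|\mF'|$ be a neighbourhood of~$g\theta$. Let $S$ be a small affinoid neighbourhood of $\theta$ in~$\bX$, and let $\mF = (S, \mathrm{id}, w)$ with $w$ large. Then Lemma~\ref{lem:compare}(2) and~(3) give
\begin{equation}\label{eqn:translate}
v_\mF(m) \geq v_{\mF'}(gm) + O(1).
\end{equation}

\subsection{Approximate characters.}

Fix $w_0 \in \bZ[1/p]_{>0}$, and put $R = p^{2l-2}w_0$. If $\theta \in \bX(C)$ and $v(\theta) > w_0$, then $\exp Y \mapsto \theta(Y)$ is a character $\chi_\theta: K_l \to (\mO_C/t^R)^\times$.

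\begin{lemma}\label{lem:fibre}
Let $l$ be sufficiently large in terms of~$w_0$. If $\theta \in \SSup(M)$ and $v(\theta) > w_0$, there is an $\mO_C$-linear surjection $M \otimes \mO_C \to \mO_C/t^R$ that is $K_l$-equivariant for the character~$\chi_\theta$.
\end{lemma}
\begin{proof}
Let $\lambda$ be a matrix over $\Lambda_l$ whose rows are the relations in a presentation of~$M$. Substituting $\theta_i^{p^l}$ for $b_i$ in its ordered expansion gives a matrix $\lambda(\theta)$ of analytic functions on~$\bX$. Modulo $t^R$ this substitution is~$\chi_\theta$.

If there is no surjection as in the lemma, then the $\mO_C$-module presented by $\lambda(\theta)$ is killed by~$t^R$. So $B\lambda(\theta) = t^R$ for some integral matrix $B$ over $\mH(\theta)$. Approximating~$tB$, we obtain an affinoid neighbourhood $S$ of $\theta$ and a matrix $B'$ over $\mO(S)^\circ$ such that $B'\lambda(\cdot) \equiv t^{R+1} \bmod t^{R+2}$ on~$S$. We may assume that $v \geq w_0$ on~$S$. Then $l$ is large for $\mF = (S, \mathrm{id}, (R+2)/p^l)$, and $\lambda \equiv \lambda(\cdot) \bmod t^{R+2}$ in~$A^\circ$. Thus $B'\lambda$ is invertible over~$A$, and $M_\mF = 0$.
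\end{proof}

\subsection{Purity.}

We use the following results of Gabber and Bj\"ork \cite[Appendix~IV]{Bjork}. Let $A$ be a complete $\bZ$-filtered ring whose graded ring is a polynomial or Laurent polynomial ring in finitely many variables over a field. Write $E^i = \Ext^i_A(-, A)$. A nonzero finitely generated module is pure of grade $c$ if and only if $E^iE^i$ vanishes on it for all $i \neq c$. In that case it has a good filtration such that all associated primes of the graded module have height~$c$.

\begin{lemma}\label{lem:pure}
Let $M$ be pure of dimension~$d$. Then $M_\mF$ has a lattice whose reduction modulo~$t$, as a sheaf on $\overline S \times \bA^N$, has all its associated points of dimension $d + \dim S$.
\end{lemma}
\begin{proof}
Write $\mO(S)^\circ$ as a quotient of the unit ball of a Tate algebra $T$ in $m$ variables, and lift the $g_i$ to elements of $t^{p^lw_0}T^\circ$. Our construction over $T$ gives an algebra $A_T$ that is flat over~$T$, with $A = A_T \otimes_T \mO(S)$. The results just quoted apply to $A_T$ and to~$\Lambda_l$.

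Since $S$ is smooth, $\mathrm{RHom}_T(\mO(S), T)$ is a line bundle in degree $j = m - \dim S$. By flatness,
\[
E^{i+j}_{A_T}E^{i+j}_{A_T}(M_\mF) \cong A \otimes_{\Lambda_l} E^i_{\Lambda_l}E^i_{\Lambda_l}(M).
\]
So $M_\mF$ is zero or pure of grade $N - d + j$ over~$A_T$. A good filtration on $M_\mF$ is the $t$-adic filtration of a lattice, and $A_T^\circ/t$ has dimension $N + m$. The lemma follows.
\end{proof}

\section{Bernstein's inequality.}\label{sec:bernstein}

In this section we bound the dimension of $M$ from below. The point is that an analytic function cannot be very small on the $K$-orbit of a Higgs field unless it is small on a whole polydisc in $2\delta$ of the variables.

\subsection{An interpolation lemma.}

Here we work on the curve for~$\bQ_p$, over a fixed field~$C$. Let $\bX_r = (1 + \fm_C)^r = H^0(\mO(1)^r)$, and let $D \subset \bX_r$ be a closed polydisc centred at the origin. By a \emph{function} we mean an analytic function bounded by $1$ on a perfected open unit polydisc. For a function $g$ and a set $Z$ of $C$-points, put $v(g, Z) = \inf_{z \in Z}v(g(z))$.

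\begin{lemma}\label{lem:remez}
Let $\Omega: \mO^r \to \mO(1)^r$ be injective. There is an integer $c > 0$ such that, for every function $g$ on $\bX_r$ and every $k \geq 1$,
\[
v(g,\ p^{-c}\Omega\bZ_p^r + p^kD) \leq ck^r\,v(g, D).
\]
\end{lemma}
\begin{proof}
We begin in one variable. Let $B = \{v(z) \geq \rho\}$ be a disc in $H^0(\mO(1/h))$. Let $T$ be the intersection of $B$ with the sections of a subsheaf $\mO^h$ of colength one. We claim that every function $g$ satisfies
\begin{equation}\label{eqn:onevariable}
v(g, T + p^kB) \leq (1 + p^hk)\,v(g, B).
\end{equation}
By approximation on $p^{-1}B$ and a Frobenius twist, we may assume that $g$ is a polynomial. Let $\nu$ be the number of its zeros in~$B$. Each disc $a + p^jB$ with $a \in T$ contains $p^h$ disjoint discs $a' + p^{j+1}B$ with $a' \in T$. So there are nested discs $B_j = a_j + p^jB$ such that $B_j$ contains at most $p^{-hj}\nu$ zeros. By (V2), the radius of $B_j$ has valuation~$p^{hj}\rho$. The Newton polygon gives
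\[
v(g, B_{j+1}) - v(g, B_j) \leq \nu\rho(p^h - 1), \qquad v(g, B) - v(g, p^{-1}B) \geq \nu\rho(1 - p^{-h}).
\]
Since $v(g, p^{-1}B) \geq 0$, this proves~\eqref{eqn:onevariable}.

Choose a chain $\Omega\mO^r = \mE_0 \subset \cdots \subset \mE_r = \mO(1)^r$ with quotients of length one, and put $H_i = H^0(\mE_i)$. The bundle $\mE_{i-1}$ is globally generated, so it contains a trivial bundle that agrees with it at the support of $\mE_i/\mE_{i-1}$. Enlarging this trivial bundle inside $\mE_i$ at that point, we obtain a map $\iota: \mO(1/h) \to \mE_i$ that is nonzero modulo~$\mE_{i-1}$. Then $\iota^{-1}(\mE_{i-1}) \cong \mO^h$, and $H_i = H_{i-1} + \iota H^0(\mO(1/h))$.

By the open mapping theorem, a bounded subset $Z_i \subset H_i$ lies in $Z + \iota B$, for a bounded set $Z \subset H_{i-1}$ and a disc~$B$. Put $Z_{i-1} = Z + \iota T \subset H_{i-1}$. Choose $k_1 \geq 0$ with $\iota(p^{k_1}B) \subset D$. We apply \eqref{eqn:onevariable}, with $k + k_1$ in place of~$k$, to the functions $z \mapsto g(\xi + \iota z)$ for $\xi \in Z + p^kD$. This gives
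\[
v(g, Z_{i-1} + p^kD) \leq c_ik\,v(g, Z_i + p^kD)
\]
for a constant~$c_i$. The lemma follows by starting from $Z_r = D$.
\end{proof}

\subsection{The inequality.}

\begin{thm}\label{thm:bernstein}
Let $M$ be a $G$-module of dimension~$d$, and let $\theta \in \SSup(M)$ be nilpotent. Then $\delta(\theta) \leq d$.
\end{thm}
\begin{proof}
Put $r = 2\delta(\theta)$. We may assume that $r > 0$. The infinitesimal action $Y \mapsto Y\theta$ defines a map $\fg \otimes \mO \to \mO(1)^N$ of generic rank $r$ on the curve for~$\bQ_p$. Choose $r$ of the~$Y_i$, spanning a lattice $\mathfrak a \cong \bZ_p^r$, and a projection $\mathrm{pr}: \bX(C) \to \bX_r$ onto $r$ of the coordinates, such that $\Omega(Y) = \mathrm{pr}(Y\theta)$ defines an injective map $\mO^r \to \mO(1)^r$. Fix $w_0 < v(\theta)$, put $D = \mathrm{pr}(D_{w_0})$, and let $c$ be as in Lemma~\ref{lem:remez}.

Fix $k \geq 1$. Put $j_0 = k + c + 1$ and $Z = \mathrm{pr}(K_{j_0}\theta)$. For $\theta' \in K_{j_0}\theta$, $Y \in \mathfrak a$ and $j \geq j_0 + c$, expanding the exponential gives
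\[
\exp(p^{j-c}Y)\theta' \in \theta' + p^{j-c}Y\theta + p^{j+k}D_{w_0}.
\]
Hence $Z + p^{j-c}\Omega\bZ_p^r \subset Z + p^{j+k}D$. Applying Lemma~\ref{lem:remez} to the functions $\xi \mapsto g(z + p^j\xi)$ for $z \in Z$, we obtain
\begin{equation}\label{eqn:step}
v(g, Z + p^{j+k}D) \leq ck^r\,v(g, Z + p^jD) \qquad (j \geq j_0 + c).
\end{equation}

Now let $l \to \infty$. The implied constants below do not depend on~$l$. Lemma~\ref{lem:fibre} gives a surjection $M \otimes \mO_C \to \mO_C/t^R$ for each of the finitely many characters $\chi_{\theta'}$ with $\theta' \in K_{j_0}\theta$. They all factor through $Q \otimes \mO_C$, where $Q = M/\fm_l^{p^{l-2}}M$. Since $\fm_2^{p^{l-2}(a+N)} \subset \fm_l^a\Lambda_2$ for every~$a$, we have $\dim Q = O(p^{2ld})$. The residue field of $C$ is infinite, so some $m \in Q \otimes \mO_C$ maps to a unit under all these surjections.

Choose an integer $e = O(p^{2ld/r})$ with $e^r > \dim Q$. There is a polynomial $P$ over $\mO_C$ in the $r$ chosen variables, of degree less than $e$ in each and with a unit coefficient, such that $P(b)m = 0$. Put $g(\xi) = P(p^l\xi)$. Then $g$ vanishes modulo $t^R$ on~$Z$, and hence on $Z + p^{l-2}D$. On the other hand $v(g, Z + p^{j_0+c}D) = O(ep^l)$, because every translate of $P$ has a unit coefficient. Iterating \eqref{eqn:step} gives
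\[
p^{2l} = O\big((ck^r)^{l/k}\,p^{2ld/r}\,p^l\big).
\]
So $2d/r \geq 1 - k^{-1}\log_p(ck^r)$. We conclude by letting $k \to \infty$.
\end{proof}

\section{Chains of submodules and a minimum principle.}\label{sec:minimum}

Throughout this section, $M$ is a pure $G$-module of dimension $d$ with nilpotent singular support. We assume given nonzero closed $G$-stable submodules $M_1 \supset M_2 \supset \cdots$ with zero intersection. We will see in \S\ref{sec:proof} that this is impossible.

\subsection{The function $u$.}

By compactness, the integers $\beta_j = p^2\min_{m \in M_j}\ord(m)$ tend to infinity. For a family $\mF$ and a point $\theta \in \bX$, define elements of $[0, \infty]$ by
\[
u(\mF) = \lim_j\ \beta_j^{-1}\inf_{m \in M_j}v_\mF(m), \qquad u(\theta) = \sup\{u(\mF) : |\mF| \text{ is a neighbourhood of } \theta\}.
\]
The bounded ambiguity in $v_\mF$ disappears in the limit.

\begin{lemma}\label{lem:u}
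The function $u$ on $\bX$ is lower semicontinuous and $G$-invariant, and $u(\theta) \geq v(\theta) - 1$. For every family $\mF$ there is a point $\theta \in |\mF|$ with $u(\theta) \leq u(\mF)$. The set where $u$ is finite is nonempty and is contained in $\SSup(M)$.
\end{lemma}
\begin{proof}
Semicontinuity is clear, and invariance follows from \eqref{eqn:translate} because $gM_j = M_j$. Suppose that $u > u(\mF)$ on~$|\mF|$. By compactness, $|\mF|$ is covered by finitely many sets $|\mF_i|$ with $u(\mF_i) > u(\mF)$, contrary to Lemma~\ref{lem:compare}(2).

By Lemma~\ref{lem:compare}(4), the family consisting of the single polydisc $D_w$, with $w \in \bZ_{>0}$, has $u(\mF) = w$. This gives the lower bound, and it gives a point with $u(\theta) \leq 1$. Finally, $u(\mF) = \infty$ if $M_\mF = 0$.
\end{proof}

Purity implies that the small values of $u$ cannot be confined to a set of small dimension. We need a version of this that allows parameters and a twist.

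\begin{pp}\label{pp:shilov}
Let $S$ and $\gamma$ be as in the definition of a family. Let $\bw \in \bZ_{>0}^N$, $h \in \mO(S)^\times$ and $\lambda \geq 0$. Define a function on $T = S \times D_\bw$ by
\[
\Psi(s, \xi) = u(\gamma(s) + \xi) + \lambda v(h(s)).
\]
Let $x_0$ be an interior point of~$T$, and let $Z \subset \overline T = \overline S \times \bA^N$ be a closed subset of dimension less than $d + \dim S$. Then there is a point $x \in T$ with $\bar x \notin Z$ and $\Psi(x) \leq \Psi(x_0)$.
\end{pp}
\begin{proof}
We may assume that $\Psi(x_0)$ is finite. Consider the family $\mF = (T, \gamma + \xi, w)$, where $w > \max_iw_i$. Put $n_j = \lfloor\lambda\beta_j\rfloor$. For an affinoid subdomain $T' \subset T$, put
\[
u_h(T') = \lim_j\ \beta_j^{-1}\inf_{m \in M_j}v_{\mF|T'}(h^{n_j}m).
\]
This lies between $u(\mF|T') + \lambda\min_{T'}v(h)$ and $u(\mF|T') + \lambda\max_{T'}v(h)$.

Up to a homeomorphism of $S \times \bX$, the map $(s, \xi) \mapsto \gamma(s) + \xi$ is the projection to~$\bX$. It is therefore open on the interior of~$T$ \cite[Corollary~3.7.4]{Berkovich}. Taking for $T'$ smaller and smaller neighbourhoods of~$x_0$, we find that $u_h(T) \leq \Psi(x_0)$.

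Now compute $v_\mF$ with the lattice of Lemma~\ref{lem:pure}. Choose $m_j \in M_j$ minimizing $v_\mF(h^{n_j}m_j)$. The leading term of $h^{n_j}m_j$ is nonzero at some associated point of the reduction of the lattice. There are finitely many associated points, so we may assume that this point does not depend on~$j$. It has dimension $d + \dim T$ in $\overline T \times \bA^N$, so its image in $\overline T$ has dimension at least $d + \dim S$. Choose a principal open subset of $\overline T$ that contains this image and misses~$Z$, and let $T'$ be its preimage in~$T$. Restriction to $T'$ localizes the reduction of the lattice, so it preserves the valuation of~$h^{n_j}m_j$. Hence $u_h(T') = u_h(T)$.

Let $\epsilon > 0$, and cover $S$ by finitely many affinoids on which $\lambda v(h)$ varies by less than~$\epsilon$. By Lemma~\ref{lem:compare}(1), the part $T''$ of $T'$ above one of them satisfies $u_h(T'') = u_h(T')$. The set $T''$ is stable under translating $\xi$ by~$D_w$. So Lemma~\ref{lem:u} gives $x \in T''$ with $\Psi(x) \leq u_h(T') + \epsilon$. Since $\Psi$ attains its minimum on~$T'$, we are done.
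\end{proof}

\subsection{Discs of Hecke modifications.}\label{sec:discs}

Let $\mE$ be a vector bundle on $X_C$ with a nilpotent Higgs field $\theta: \mE \to \mE \otimes \mL$. Let $\phi$ be a nilpotent endomorphism of the generic fibre of $\mE$ that commutes with~$\theta$. Let $s$ be a nonzero section of $\mO(1)$, with divisor~$y$. For a section $\sigma$ of $\mO(1)$, define $\mE_\sigma$ to agree with $\mE$ away from $y$ and to have completed stalk
\[
\exp\big((\sigma/s)\phi\big)\,\widehat{\mE}_y
\]
at~$y$. This is a family of bundles over the perfected open disc $H^0(\mO(1))$, and $\theta$ is a Higgs field on each~$\mE_\sigma$. The exponential acts unipotently on each $\ker\theta^m$, so the ranks and degrees of these kernels do not depend on~$\sigma$. When $\mE_\sigma$ is trivial we obtain a $G$-orbit in~$\bX$, and we write $u(\sigma)$ for the value of $u$ on this orbit.

Call a point $\theta \in \bX$ \emph{extremal} if $u(\theta) < \infty$ and $\kappa(\theta)$ is maximal among the points where $u$ is finite. Extremal points exist by Lemma~\ref{lem:u}. They satisfy $\delta(\theta) \leq d$ by Theorem~\ref{thm:bernstein}.

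\begin{thm}\label{thm:minimum}
Let $\theta \in \bX(C)$ be extremal, and let $\phi$ and $s$ be as above for $\mE = \mO^n$. Let $\Delta \subset H^0(\mO(1))$ be a closed disc centred at~$0$, with Gauss point~$\eta$. Assume that $\mE_\sigma$ is trivial at every geometric point of~$\Delta$. Then $u(\eta) \leq u(\theta)$.
\end{thm}
\begin{proof}
By (V3), every point of $\Delta$ has an affinoid neighbourhood $U$ with a pro-\'etale $K$-torsor $\widetilde U \to U$ on which the family is trivialized. The Higgs field gives a $K$-equivariant map $\tilde\gamma: \widetilde U \to \bX$. In particular $u$ is lower semicontinuous on~$\Delta$. Choose a point where $u$ is minimal, and let $z^*$ be the last point on the path from it to $\eta$ where the minimum is attained. We assume that $z^* \neq \eta$ and derive a contradiction.

\paragraph{Reduction to a local inequality.} Let $\theta^*$ be the image under $\tilde\gamma$ of a point above~$z^*$, and let $\mathcal U$, $\bw$, $k_0$ be as in Proposition~\ref{pp:tangent}. We shrink $U$ so that $\tilde\gamma(\widetilde U) \subset \mathcal U$ and
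\[
U = \{z : v(z - c_0) \geq \rho_0, \text{ and } v(z - c_i) \leq \rho_i \text{ for } 1 \leq i \leq r\}.
\]
Here the $\rho_i$ are rational, all the inequalities are strict at~$z^*$, and $c_1, \ldots, c_r$ lie in the closed disc defined by~$z^*$. (We take $r = 0$ if $z^*$ has type 1 or~4.) Let $\eta_0, \ldots, \eta_r$ be the corresponding boundary points, and put $h = \prod_{i \geq 1}(z - c_i)$. We claim that for every $\lambda > 0$ there is an index $i$ with
\begin{equation}\label{eqn:local}
u(\eta_i) + \lambda v(h(\eta_i)) \leq \mu, \qquad \text{where } \mu = u(z^*) + \lambda v(h(z^*)).
\end{equation}
This gives the contradiction. For $i \geq 1$ we have $u(\eta_i) \geq u(z^*)$ and $v(h(\eta_i)) > v(h(z^*))$. For $i = 0$ we have $u(\eta_0) > u(z^*)$, so \eqref{eqn:local} fails when $\lambda$ is small.

\paragraph{Spreading out.} Fix $k \geq k_0$ such that $p^k\bw$ is integral, and write $D = D_{p^k\bw}$. The functions on $\widetilde U$ are limits of $p$-power roots of functions on finite \'etale covers of~$U$. So there is such a cover~$U'$, with a map $\gamma$ from its perfection to $\bX$, such that $\tilde\gamma - \gamma$ takes values in the open polydisc $\{v(\xi_i) > p^kw_i\}$.

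We now descend these data to~$\bk$. A finite tuple of elements of~$C$, including the~$c_i$, defines a point $\beta$ of an affine space over~$\bk$. For an affinoid neighbourhood $B$ of~$\beta$, the inequalities above define a domain $U_B \subset B \times \bA^1$. The ring $\mO(U)$ is the completed direct limit of the rings $\mO(U_B)$, over all tuples and all~$B$. By henselian approximation \cite[\S 5.4]{GR}, $U'$ is the base change of a finite \'etale cover $S$ of some~$U_B$. After a further approximation we may assume that $\gamma$ is defined on~$S$.

Define $\Psi$ on $T = S \times D$ as in Proposition~\ref{pp:shilov}, and let $T_\mu$ be the compact set where $\Psi \leq \mu$. The point $\theta^*$ gives an interior point $x_0$ of $T$ with $\Psi(x_0) = \mu$.

\paragraph{The dimension count.} Let $V \subset \bA^N$ be the union of the coordinate subspaces of dimension~$d$. Let $(s, \xi)$ be a point of $T_\mu$ lying over~$\beta$, and lift $s$ to a point $\tilde z$ of~$\widetilde U$. The function $u$ is finite at $\theta' = \gamma(s) + \xi$. So $\theta'$ is nilpotent and $\kappa(\theta') \leq \kappa(\theta^*)$. Proposition~\ref{pp:tangent} applies to $\tilde\gamma(\tilde z)$ and~$\theta'$. Since $\delta(\theta^*) \leq d$, it shows that $\bar\xi \in V$. The condition $\bar\xi \notin V$ is closed. After shrinking~$B$, we therefore have $\bar\xi \in V$ on the whole of~$T_\mu$.

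Let $Z_0 \subset \overline S$ be closed and nowhere dense. Proposition~\ref{pp:shilov}, applied to $Z = Z_0 \times V$, gives a point of $T_\mu$ with $\bar s \notin Z_0$. These conditions are closed, so by compactness there is a point of $T_\mu$ for which $\bar s$ is a generic point of~$\overline S$. Then $s$ is a Shilov point of~$S$. It lies over a Shilov point of~$U_B$, hence over one of the points $\eta_i$ in a fibre of $U_B \to B$. These points form finitely many continuous sections over~$B$. Shrinking $B$ to $\beta$ and using compactness again, we obtain such a point of $T_\mu$ over $\beta$ itself.

We have thus found, for each large~$k$, a point $\tilde z \in \widetilde U$ above some $\eta_i$ and a point $\theta' \in \tilde\gamma(\tilde z) + D_{p^k\bw}$ such that $u(\theta') + \lambda v(h(\eta_i)) \leq \mu$. Letting $k \to \infty$ and using lower semicontinuity, we obtain~\eqref{eqn:local}.
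\end{proof}

\section{Moving a Higgs field to the origin.}\label{sec:moves}

\subsection{Moves.}

We work over a field $\bC$ whose residue field has uncountable transcendence degree. A complete algebraically closed subfield containing $\bk$ is \emph{small} if it has a countable dense subset. Any finite collection of bundles, sections and points on $X_\bC$ is defined over a small subfield. We call $\sigma \in H^0(X_\bC, \mO(1)) = \fm_\bC$ \emph{generic} over a small field $C_0$ if $v(\sigma)$ is rational and $\sigma$ lies over the Gauss point of the disc $\{v(z) \geq v(\sigma)\}$ over~$C_0$. Generic elements exist, and if $\sigma$ is generic then so is $\varpi^j\sigma$ for every $j \in \bZ$. No nonzero rational function defined over $C_0$ has a zero or a pole at the divisor of a generic element.

Let $\theta \in \bX(\bC)$ be nilpotent, and let $\mathcal K$ be the function field of~$X_\bC$. After trivializing $\mL$ generically, $\theta$ becomes a nilpotent matrix $\vartheta$ over~$\mathcal K$. Decompose $\mathcal K^n$ into Jordan blocks, with projectors~$e_\nu$, and put
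\[
\Phi = \{\vartheta^ke_\nu : k \geq 1\}.
\]
This is a finite set of commuting nilpotent matrices.

A \emph{system} is a tuple $\mP = (\mP_a)$ of trivial bundles with the following two properties. The generic fibres of the $\mP_a$ are the nonzero graded pieces of a $\Phi$-stable filtration of~$\mathcal K^n$, and $\theta$ maps each $\mP_a$ to $\mP_a \otimes \mL$. Let $\nu(\mP) \in (0, \infty]$ be the supremum of $\min_av(\theta|\mP_a)$ over all trivializations of the~$\mP_a$. Here $v$ is defined for matrices of any size as it was on~$\bX$.

\begin{defn}
A \emph{move} replaces a system $\mP$ by $\mP_\sigma = (\mP_{a,\sigma})$, formed as in \S\ref{sec:discs} from some $\phi \in \Phi$ and some~$s$. We require that $\sigma$ is generic over a small field of definition of all the other data, and that the bundles $\mP_{a,z}$ are trivial at every geometric point $z$ of the disc $\{v(z) \geq v(\sigma)\}$.
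\end{defn}

\begin{pp}\label{pp:moves}
For every system $\mP$ and every real number~$A$, some finite sequence of moves transforms $\mP$ into a system with $\nu > A$.
\end{pp}

We first study the effect of small moves on hulls.

\begin{lemma}\label{lem:small}
Let $\mE$ be one of the bundles of a system. Let $\mA \subset \mE$ be a line subbundle killed by $\phi \in \Phi$, and let $W$ be its hull. Let $s$ have divisor~$y$, and assume that $\phi$ is regular at~$y$. Let $\sigma$ be generic over a small field of definition~$C_0$, and put $\sigma_j = \varpi^j\sigma$. Then, for large~$j$, the hull of $\mA$ in the trivial bundle $\mE_{\sigma_j}$ has rank at least $\rank W$. The inequality is strict if $\phi(y)$ does not preserve the fibre of~$W$.
\end{lemma}
\begin{proof}
Apply (V3) over the profinite set $\{\sigma_j\}_{j \gg 0} \cup \{0\}$, on which every pro-\'etale torsor is trivial. We obtain isomorphisms $h_j: \mE_{\sigma_j} \to \mE$ that tend to $1$ in $H^0(\mathcal{E}nd(\mE)(ey))$, for some~$e$. Let $W_j$ be the hull of $h_j(\mA)$. Any limit of the $W_j$ in a Grassmannian over $L$ contains~$\mA$, and hence contains~$W$. This proves the first assertion.

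Suppose that $\phi(y)$ does not preserve the fibre of $W$ but that $\rank W_j = \rank W$ for infinitely many~$j$. Along these indices $W_j \to W$. After multiplying $h_j$ by constant matrices that tend to~$1$, we may assume that $W_j = W$. Then $h_j$ induces a section $\psi_j$ of $\mH(ey)$, where
\[
\mH = \mathcal{H}om(W/\mA, \mE/W).
\]
The bundle $\mH$ has strictly negative slopes. The endomorphism $\phi$ induces a local section $\bar\phi$ of $\mH$ that does not vanish at~$y$.

The map that takes a section of $\mH(ey)$ to its polar part is a closed embedding. Indeed, on the larger Banach space $H^0(\mathcal{H}om(W, \mE/W)(ey))$ this map is surjective with finite-dimensional kernel, and the kernel meets $H^0(\mH(ey))$ in $H^0(\mH) = 0$. Now $h_j\exp((\sigma_j/s)\phi)$ is regular at $y$ and tends to~$1$. So the polar part of $\varpi^{-j}\psi_j$ tends to that of $-(\sigma/s)\bar\phi$. It follows that some section of $\mH(ey)$ has this polar part.

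This is a section of the bundle $\mH' \supset \mH$ obtained by allowing a simple pole at $y$ along~$\bar\phi$. The colength is one, so $\mH'$ has slopes at most zero. As $\mH'$ is defined over~$C_0$, so are all its sections. Thus the value of $\sigma$ at $y$ is defined over~$C_0$. Then so is~$\sigma$, because the sections vanishing at $y$ form the line~$Ls$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pp:moves}]
If $\Phi$ acts by zero on every~$\mP_a$, then so does~$\theta$, and $\nu(\mP) = \infty$. Otherwise choose $\phi = \vartheta^ke_\nu \in \Phi$, with $k$ maximal, that is nonzero on some~$\mP_a$. Let $I$ be the set of indices $a$ for which it is nonzero. For $a \in I$, the image of $\phi$ on $\mP_a$ is killed by~$\Phi$, by the maximality of~$k$. It is also a subquotient of a single Jordan block. So it has rank one. Let $\mA_a \subset \mP_a$ be its saturation, and let $W_a$ be the hull of~$\mA_a$.

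We use the same $\phi$ for all systems with the same filtration. We argue by descending lexicographic induction on the triple
\[
\Big(\text{number of bundles in } \mP,\quad \sum_{a \in I}\deg\mA_a,\quad \sum_{a \in I}\rank W_a\Big),
\]
whose entries are at most $n$, $0$ and~$n$ respectively. There are three cases.

\paragraph{Case 1: some $W_a$ is proper and $\Phi$-stable.} Replace $\mP_a$ by $W_a$ and $\mP_a/W_a$, and apply the inductive hypothesis to the refined system. A move for the refined system is also a move for~$\mP$, because extensions of trivial bundles are trivial. The value of $\nu$ for an extension is at least its value for the graded pieces, because conjugation by a block scalar matrix makes the off-diagonal block as small as we like.

\paragraph{Case 2: some $W_a$ is not stable under some $\phi' \in \Phi$.} Take $s$ generic, so that $\phi'$ is regular at $y$ and $\phi'(y)$ does not preserve the fibre of~$W_a$. By (V3) and Lemma~\ref{lem:small}, a sufficiently small move with $\phi'$ increases the third entry of our triple. It preserves the other two, because $\phi'$ kills all the lines~$\mA_a$.

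\paragraph{Case 3: $W_a = \mP_a$ for all $a \in I$.} Take $s$ generic, and let $z$ be a local parameter at~$y$. For $a \in I$ we can write $\phi = e \otimes e^*$ on $\mP_a$ near~$y$. Here $e$ generates~$\mA_a$, the linear form $e^*$ is nonzero at~$y$, and $e^*(e)$, $\theta e$ and $e^*\theta$ all vanish.

Let $\mP_a^+ \supset \mP_a$ be obtained by adjoining $z^{-1}e$ at~$y$. A nonzero map $\mP_a^+ \to \mO$ would be a constant linear form on $\mP_a$ that kills~$e(y)$. Since $s$ is generic, this form would kill~$\mA_a$, contrary to $W_a = \mP_a$. Hence $\mP_a^+ \cong \mO(1/h)$, where $h = \rank\mP_a$.

Let $\epsilon$ be the linear form on the fibre of $\mP_a^+$ at $y$ that kills $\mP_a$ and takes the value $1$ on~$z^{-1}e$. The kernels of the forms $\epsilon - ce^*$, for $c$ in the projective line over the residue field at~$y$, form a family of subsheaves $\mP_a[c] \subset \mP_a^+$ of colength one. They are all $\theta$-stable, and \emph{they are all trivial}. For $a \notin I$ put $\mP_a[c] = \mP_a$. We have obtained a family of systems over~$\bP^1$, and
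\[
\mP_\sigma = \mP[c] \qquad \text{for } c = (z\sigma/s)(y).
\]
In particular every generic $\sigma$ defines a move.

For $a \in I$, the bundle $\mP_a[\infty]$ contains~$z^{-1}e$, so the degree of $\mA_a$ has increased by one. By induction, some finite sequence of moves transforms $\mP[\infty]$ into a system with $\nu > A$. Apply the same modifications to the whole family~$\mP[c]$. By (V3) and the quasicompactness of discs, the triviality conditions for these moves and the final inequality $\nu > A$ continue to hold when $|c|$ is sufficiently large.

Now choose $\sigma$ generic over a small field containing the data of all these moves. After replacing $\sigma$ by $\varpi^{-j}\sigma$, the corresponding $|c|$ is as large as we like. The parameters of the other moves remain generic when $\sigma$ is adjoined to their fields of definition, by the exchange property for algebraic independence in the residue field. The move defined by~$\sigma$, followed by these moves, is the required sequence.
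\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}.}\label{sec:proof}

Let $M$ be a $G$-module with nilpotent singular support. It is Noetherian. If it has infinite length, it therefore contains a strictly decreasing sequence of closed $G$-stable submodules~$M_j$. Dividing by their intersection, we may assume that $\bigcap_jM_j = 0$.

Let $M^{(d)}$ be the largest $\Lambda_2$-submodule of $M$ of dimension at most~$d$. It is $G$-stable, because it does not depend on the choice of open uniform subgroup. The quotients $M^{(d)}/M^{(d-1)}$ are pure or zero. For some~$d$, the images of the $M_j \cap M^{(d)}$ in $M^{(d)}/M^{(d-1)}$ are all nonzero. These images have zero intersection, by compactness. Replacing $M$ by this subquotient, we are in the situation of \S\ref{sec:minimum}.

Let $\theta$ be an extremal point, realized over a field $\bC$ as above. Apply Proposition~\ref{pp:moves} to the system consisting of the single bundle~$\mO^n$, with $A = u(\theta) + 1$. Each move preserves the type. By Theorem~\ref{thm:minimum}, it therefore takes an extremal point to an extremal point and does not increase~$u$. Since $u$ is $G$-invariant, we arrive at a point $\theta' \in \bX$ with
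\[
u(\theta') \leq u(\theta) \quad \text{and} \quad v(\theta') > u(\theta) + 1.
\]
This contradicts Lemma~\ref{lem:u}. \qed

\section{Infinitesimal characters.}\label{sec:casimir}

Let $Z(\fg)$ be the centre of the enveloping algebra of $\fg$ over~$\bQ_p$, and let $D(K)$ be the algebra of locally $\bQ_p$-analytic distributions on $K$ with values in~$E$. A mod~$p$ Hecke eigenspace is not known a priori to lift to characteristic zero, so we work with families.

\begin{thm}\label{thm:casimir}
Let $\tM$ be a finitely generated $\mO_E[\![K]\!]$-module without $p$-torsion, with a compatible action of $G$ and a commuting continuous action of $\mO_E[\![y_1, \ldots, y_s]\!]$. Assume that every $z \in Z(\fg)$ acts on $D(K) \otimes_{\mO_E[\![K]\!]} \tM$ as a power series $\zeta(z) \in E[\![y_1, \ldots, y_s]\!]$ that converges on the open unit polydisc. Then $M = \tM/(p, y_1, \ldots, y_s)$ has nilpotent singular support.
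\end{thm}
\begin{proof}
Let $\theta \in \bX$ not be nilpotent. We will lift a family around $\theta$ to characteristic zero, in such a way that some $z \in Z(\fg)$ becomes very large while $\zeta(z)$ remains bounded.

\paragraph{Bounding $\zeta(z)$.} Let $J = (y_1, \ldots, y_s)$. By the Artin--Rees lemma there is $e \geq 1$ such that $p\tM \cap J^{a+e}\tM \subset pJ^{a+1}\tM$ for all $a \geq 0$. Put
\[
\tM' = \sum_{a \geq 0}p^{-a}J^{ea}\tM \subset \tM[1/p].
\]
This is a finitely generated module over $\bZ_p[\![K]\!][T]$, where the central variables $T = (T_\alpha)_{|\alpha| = e}$ act as~$y^\alpha/p$. For $m_a \in J^{ea}\tM$, we send $\sum_ap^{-a}m_a$ to the class of~$m_0$. This is a well-defined surjection $\tM' \to M$. Indeed, if the sum is zero and its last term has index $a \geq 1$, then $m_a/p$ lies in $J^{e(a-1)+1}\tM$ and can be absorbed in~$m_{a-1}$; repeating this shows that $m_0 \in J\tM$. On $\tM'$, every monomial $y^\alpha$ is divisible by $p^{\lfloor|\alpha|/e\rfloor}$.

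\paragraph{Choice of a family.} There is a homogeneous invariant $P \in \mathrm{Sym}\,\fg$, of some degree $i > 0$, such that $P(\theta)$ is a nonzero section of $\mO(i)$ on the curve for~$\bQ_p$. Choose $z \in Z(\fg)$ with symbol~$P$. Let $\infty_j$ be the untilt defined by $p = [t]^j$, with the absolute value $|p| = p^{-1}$. The $\infty_j$ with $p \nmid j$ give distinct points of the curve. So $P(\theta)(\infty_{j_1}) \neq 0$ for some~$j_1$. Choose a rational neighbourhood $S \subset D_{w_0}$ of $\theta$ on which $|P(\xi)(\infty_{j_1})|$ is constant. The equation $\varphi(P(\xi)) = p^iP(\xi)$ gives a constant $c > 0$ such that
\begin{equation}\label{eqn:large}
|P(\xi)(\infty_j)| = cj^i \qquad \text{for all } \xi \in S \text{ and } j \in j_1p^{\bZ_{\geq 0}}.
\end{equation}
Let $\mF = (S, \mathrm{id}, w)$, where $w$ is a large number to be specified. Fix a large~$l$.

\paragraph{Lifting.} Let $j_0 \geq p^{2l}w_0$. Lift the inequalities defining $S$ to the ring $\bZ_p[\![t]\!]\langle p/t^{j_0}\rangle[1/t]$, and adjoin the $T_\alpha$ as Tate variables. We carry out the construction of \S\ref{sec:support} over the resulting Noetherian ring, with $\bZ_p[\![K_l]\!]$ in place of~$\Lambda_l$. The centres are $g_k = (1 + X_k)^{p^l} - 1$, where the $X_k$ are the coordinates on~$S$. The estimate for commutators still holds, by the choice of~$j_0$. We obtain a Noetherian Banach algebra $A^\natural$ without $p$-torsion, such that $A^\natural/p = A_{\mF,l}\langle T\rangle$.

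The proof of Lemma~\ref{lem:algebra} shows that $A^\natural/p$ is flat over the $\fm_l$-adic completion of $\Lambda_l[T]$, and hence over $\Lambda_l[T]$. It follows that
\[
\mN = A^\natural \otimes_{\bZ_p[\![K_l]\!][T]} \tM'
\]
has no $p$-torsion. The module $\mN/p$ surjects onto~$M_\mF$. By the Artin--Rees lemma, multiplication by $p$ on $\mN$ raises $t$-adic valuations by at most a constant. So if $p - t^j$ is surjective on $\mN$ for some $j$ larger than this constant, then $p$ is surjective, by successive approximation. It therefore suffices to prove that $\mN_j = \mN/(p - t^j)$ vanishes for all large $j \in j_1p^{\bZ_{\geq 0}}$.

\paragraph{The estimate.} The algebra $A_j = A^\natural/(p - t^j)$ lies over an affinoid $S_j$ over $\bQ_p(p^{1/j})$. We norm it using the spectral norm on $\mO(S_j)$. If $\|x\| \leq p^{-\epsilon}$, then $\|\log(1 + x)\| \leq 1/\epsilon$. Put $\lambda_k = \log(1 + X_k) \in \mO(S_j)$. Since $Y_k = p^{-l}\log(1 + b_k)$, we obtain
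\[
\|\lambda_k\| \leq j/w_0, \qquad \|Y_k - \lambda_k\| \leq j/w.
\]
Hence $\|z - P(\lambda)\| \leq c'(j^i/w + j^{i-1})$, where $c'$ depends only on $z$ and~$w_0$.

A geometric point of $S_j$ can be written as $1 + X_k = (1 + \xi_k)^\sharp$, for a point $\xi \in \bX$ with values in the tilt. If $j$ is large then $\xi \in S$, because $\xi_k \equiv X_k$ modulo~$p$. At this point $P(\lambda) = P(\xi)(\infty_j)$. So $|P(\lambda)| = cj^i$ everywhere on~$S_j$, by~\eqref{eqn:large}. We now take $w > 2c'/c$. For large~$j$, the element $z$ is then invertible in~$A_j$, and $\|z^{-1}\| \leq c^{-1}j^{-i}$.

The map $\bZ_p[\![K_l]\!] \to A_j$ extends to the distribution algebra, since $\|b_k\| < 1$. The element $z$ is central in~$A_j$, and $\mN_j$ is generated by the image of~$\tM$. So $z = \zeta(z)$ on~$\mN_j$. For the lattice generated by~$\tM'$, the operator $\zeta(z)$ has norm bounded independently of~$j$. When $j$ is large, the identity map $z^{-1}\zeta(z)$ of $\mN_j$ thus has norm less than one. Hence $\mN_j = 0$, and $\theta \notin \SSup(M)$.
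\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:banach}]
Let $\Pi^0$ be the unit ball, and put $\tM = \Hom_{\mO_E}(\Pi^0, \mO_E)$. Then $\tM/p$ is dual to~$\Pi^0/p$. The module $D(K) \otimes \tM$ is dual to the space of locally analytic vectors of~$\Pi$ \cite[Theorem~7.1]{ST}. Apply Theorem~\ref{thm:casimir} with $s = 0$, and then Theorem~\ref{thm:main}.
\end{proof}

\section{Global applications.}\label{sec:global}

Let $F$ be a CM field with maximal totally real subfield~$F^+$. Let $\mathbf U$ be a unitary group in $n$ variables for $F/F^+$ that is compact at all infinite places. We make the usual assumptions that $F/F^+$ is unramified and $\mathbf U$ is quasisplit at all finite places, and that the places above $p$ split in~$F$. Fix a place $v \mid p$ of~$F^+$ and a place $\tilde v$ of $F$ above it. Put $L = F_{\tilde v}$, so that $\mathbf U(F^+_v) \cong G$.

Let $U^v \subset \mathbf U(\bA_{F^+}^{\infty,v})$ be any compact open subgroup. For $A = k_E$ or~$\mO_E$, let $S(U^v, A)$ be the space of continuous functions
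\[
\mathbf U(F^+)\backslash\mathbf U(\bA_{F^+}^\infty)/U^v \to A.
\]
Let $\bT$ be the polynomial $\mO_E$-algebra on the spherical Hecke operators at the split places outside a finite set, which contains the places above $p$ and those where $U^v$ is not hyperspecial. It acts on these spaces and commutes with~$G$. Let $\bar r: G_F \to \GL_n(k_E)$ be the Galois representation attached to a maximal ideal $\fm$ in the support of $S(U^v, k_E)$, and put
\[
\pi(\bar r) = S(U^v, k_E)[\fm].
\]

\begin{thm}\label{thm:global}
If $\bar r$ is absolutely irreducible, then $\pi(\bar r)$ has finite length as a representation of $\GL_n(L)$.
\end{thm}
\begin{proof}
We may enlarge~$E$. Shrinking $U^v$ only enlarges $\pi(\bar r)$, so we may assume that $U^vK$ is neat. Let $\tM$ be the $\mO_E$-dual of $S(U^v, \mO_E)_\fm$. We use the following standard facts, for which see \cite[\S 9]{DPS}.
\begin{enumerate}
\item The module $\tM$ is finite projective over $\mO_E[\![K]\!]$, and $\tM/\fm$ is dual to $\pi(\bar r)$.
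\item The completed Hecke algebra $\bT_\fm$ acting on $\tM$ is a complete Noetherian local ring, and it carries a lift $r$ of~$\bar r$.
\item Let $V$ be an irreducible algebraic representation of $\mathrm{Res}_{L/\bQ_p}\GL_n$. Then $\Hom_K^{\mathrm{cont}}(\tM, V)$ is a space of classical automorphic forms, on which $\bT_\fm[1/p]$ acts semisimply. At each system of eigenvalues, $r|_{G_L}$ has the Hodge--Tate weights that correspond to~$V$.
\end{enumerate}
By the Harish-Chandra isomorphism, the Sen polynomial of $r|_{G_L}$ defines a homomorphism $\zeta$ from $Z(\fg)$ to the ring of functions on the rigid generic fibre of~$\bT_\fm$. At the points in~(3) it specializes to the infinitesimal character of~$V$.

We now argue as in \cite[Theorem~1.1]{DPS}. For $z \in Z(\fg)$, the endomorphism $z - \zeta(z)$ of the finite projective module $D(K) \otimes \tM$ is killed by every map to an algebraic representation. Polynomial functions are dense in the locally analytic functions on~$K$, so this endomorphism is zero.

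Write $\bT_\fm$ as a quotient of $\mO_E[\![y_1, \ldots, y_s]\!]$. Each $\zeta(z)$ extends to the open unit polydisc. Theorem~\ref{thm:casimir} shows that $\tM/\fm$ has nilpotent singular support, and Theorem~\ref{thm:main} completes the proof.
\end{proof}

\begin{cor}
Assume that $\bar r$ is absolutely irreducible. Then $\pi(\bar r)$ is generated by $\pi(\bar r)^{K_l}$ for some~$l$, and every vector of $S(U^v, k_E)_\fm$ generates a representation of $\GL_n(L)$ of finite length.
\end{cor}
\begin{proof}
A representation of finite length is finitely generated. For the second assertion, every vector is killed by a power of~$\fm$. Since $\bT_\fm$ is Noetherian, $S(U^v, k_E)[\fm^{a+1}]/S(U^v, k_E)[\fm^a]$ embeds in a finite direct sum of copies of $\pi(\bar r)$ for every~$a$.
\end{proof}

\begin{thebibliography}{BHH$^+$25b}

\bibitem[AW13]{AW} K.~Ardakov and S.~Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. \textbf{178} (2013).

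\bibitem[Ber93]{Berkovich} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem[Ber96]{Berthelot} P.~Berthelot, \emph{$\mathcal D$-modules arithm\'etiques I}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{29} (1996).

\bibitem[Ber26]{Bertoletti} L.~Bertoletti, \emph{Finite length for unramified $\GL_2$: beyond multiplicity one}, arXiv:2505.20134, and its sequel on the non-semisimple case, arXiv:2607.23129.

\bibitem[Bj\"o93]{Bjork} J.-E.~Bj\"ork, \emph{Analytic $\mathcal D$-modules and applications}, Kluwer, 1993.

\bibitem[BL93]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Formal and rigid geometry II. Flattening techniques}, Math. Ann. \textbf{296} (1993).

\bibitem[BHH$^+$25a]{BHHMS2} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra and B.~Schraen, \emph{Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$}, Mem. Amer. Math. Soc. \textbf{315} (2025).

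\bibitem[BHH$^+$25b]{BHHMS3} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra and B.~Schraen, \emph{Finite length for unramified $\GL_2$}, arXiv:2501.03644.

\bibitem[BP12]{BP} C.~Breuil and V.~Pa\v{s}k\={u}nas, \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}, Mem. Amer. Math. Soc. \textbf{216} (2012).

\bibitem[Din26]{Ding} P.~Ding, \emph{Finite length of locally analytic vectors for $\GL_2(F)$ and $D_F^\times$}, arXiv:2610.15841.

\bibitem[DPS25]{DPS} G.~Dospinescu, V.~Pa\v{s}k\={u}nas and B.~Schraen, \emph{Infinitesimal characters in arithmetic families}, Selecta Math. \textbf{31} (2025).

\bibitem[DL21]{DL} A.~Dotto and D.~Le, \emph{Diagrams in the mod $p$ cohomology of Shimura curves}, Compos. Math. \textbf{157} (2021).

\bibitem[DLLM26]{DLLM} A.~Dotto, D.~Le, B.~V.~Le~Hung and S.~Morra, \emph{A note on finite length for $\GL_2$}, arXiv:2611.20896.

\bibitem[FF18]{FF} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

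\bibitem[FS21]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Fon26]{Fong} H.~L.~Fong, \emph{Higgs bundles on the Fargues--Fontaine curve}, arXiv:2606.06092.

\bibitem[GR03]{GR} O.~Gabber and L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. \textbf{1800}, Springer, 2003.

\bibitem[HW22]{HW} Y.~Hu and H.~Wang, \emph{On the mod $p$ cohomology for $\GL_2$: the non-semisimple case}, Camb. J. Math. \textbf{10} (2022).

\bibitem[KL15]{KL} K.~Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque \textbf{371} (2015).

\bibitem[Lau88]{Laumon} G.~Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. \textbf{57} (1988).

\bibitem[Loe85]{Loeb} J.-J.~Loeb, \emph{Action d'une forme r\'eelle d'un groupe de Lie complexe sur les fonctions plurisousharmoniques}, Ann. Inst. Fourier \textbf{35} (1985).

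\bibitem[ST03]{ST} P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. \textbf{153} (2003).

\bibitem[Sor26]{Sorgdrager} R.~Sorgdrager, \emph{Gelfand--Kirillov dimensions and the $p$-adic Langlands program}, PhD thesis, 2026; see also arXiv:2602.08856.

\bibitem[Tim26]{Timmins} J.~Timmins, \emph{The canonical dimension of modules for Iwasawa algebras}, Selecta Math. \textbf{32} (2026).

\bibitem[Ven02]{Venjakob} O.~Venjakob, \emph{On the structure theory of the Iwasawa algebra of a $p$-adic Lie group}, J. Eur. Math. Soc. \textbf{4} (2002).

\bibitem[Zha26]{Zhao} J.~Zhao, \emph{Ramified tori and Gelfand--Kirillov dimension of mod $p$ representations}, with an appendix by Y.~Hu, arXiv:2611.04350.

\end{thebibliography}

\end{document}
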